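\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}

\def\RR{{\mathbb R}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\C{{\mathcal C}}
\def\F{{\mathcal F}}
\def\H{{\mathcal H}}
\def\K{{\mathcal K}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\T{{\mathcal T}}
\def\U{{\mathcal U}}
\def\gv{{\mathfrak v}}
\def\gz{{\mathfrak z}}
\def\gk{{\mathfrak k}}
\def\Ad{{\rm Ad}\,}
\def\id{{\rm id}}
\def\geo{\varphi_{\rm geo}}
\def\e{\varepsilon}
\def\<{\langle}
\def\>{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\begin{document}
\title{Thermal States and Gauge Symmetry\\ in Non-Rational Conformal QFT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\A$ be a strongly additive conformal net with central charge $c$. Suppose that the vacuum mutual information of two intervals at distance $\e$ is $\frac c6\log\frac1\e+O(\log\log\frac1\e)$. We prove that $\A$ is the fixed point net, under a compact Lie group $G$, of the tensor product of finitely many $U(1)$-current nets and a completely rational net. The group and the larger net are constructed canonically from $\A$. We then determine all KMS states of $\A$ w.r.t.\ translations: the primary ones are geometric states with a chemical potential, and they correspond bijectively to the $G$-orbits in a finite-dimensional space of currents. The main step is to show that the tangent vectors to the space of sectors at the vacuum have finite statistics.
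\end{abstract}

\section{Introduction}

When a quantum system has several equilibrium states at one temperature, one looks for a conserved charge that distinguishes them. The theorem of Araki, Haag, Kastler and Takesaki \cite{AHKT} explains how this happens if the observables are the fixed points of a compact gauge group in a field algebra: a chemical potential appears as an element of the Lie algebra. A chiral conformal QFT comes with no such field algebra. Its sectors have braid statistics, and outside the rational case they may form continua and have infinite index.

Camassa, Longo, Tanimoto and Weiner \cite{CLTW1} constructed a geometric KMS state on every conformal net and proved that a completely rational net has no other. In \cite{CLTW2} they classified the KMS states of two non-rational models, the $U(1)$-current net and the Virasoro net with $c=1$. For the latter they used the fact that it is the $SO(3)$-orbifold of a rational net. Structure results for non-rational theories have been obtained mainly at this value of the central charge, see \cite{Xu05,CGG}. In this paper we show that the orbifold description is forced, at any central charge, by a condition on the entropy of the vacuum.

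Let $\A$ be a conformal net, and let $m(\ell)$ be the vacuum mutual information of two intervals $(a_1,b_1)$, $(a_2,b_2)$ of the real line, as a function of
\begin{equation}\label{ell}
\ell=\log\frac{(a_2-a_1)(b_2-b_1)}{(a_2-b_1)(b_2-a_1)} .
\end{equation}
Thus $\ell\sim\log\frac1\e$ when the gap $\e=a_2-b_1$ closes. For free fermions $m(\ell)=\frac c6\ell$, and passing to a finite index subnet changes this by a bounded amount \cite{LX18}; see \cite{Xu26} for recent work on the relation with the global index. Casini, Huerta, Mag\'an and Pontello \cite{CHMP} found that taking fixed points under a Lie group produces a correction proportional to $\log\ell$. Our hypothesis is that the correction is no larger than this:
\begin{equation}\label{hyp}
m(\ell)=\frac c6\,\ell+O(\log\ell),\qquad \ell\to\infty .
\end{equation}
Nothing is assumed about the sectors, the generators or the symmetries of $\A$.

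Our main result is the following (Theorem \ref{structure}). If $\A$ is strongly additive and satisfies \eqref{hyp}, then
\[
\A=\big(\U^{\otimes n}\otimes\C\big)^G ,
\]
where $\U$ is the $U(1)$-current net, $\C$ is completely rational and $G$ is a compact Lie group. So the classification of these nets reduces to that of rational nets and their symmetries. In particular $c$ is a rational number. The thermal states can then be listed (Theorem \ref{kms}). Let $\gv$ be the space of currents of $\U^{\otimes n}\otimes\C$ whose charges commute with $\A$. The primary KMS states of $\A$ are in bijection with $\gv/G$, and at most $c$ real parameters are needed to describe them.

The proof has three steps. First we extend the standard representation of the two-interval algebra to a representation of the net, in the spirit of \cite{KLM,BDH}, and bound the energy of the vacuum vector in it by $\frac c6-m'(\ell)$, up to an exponentially small error. A relation of this kind between energy and entropy variation appears in the physics literature \cite{BCS}. Next we show that a non-rational net has sectors of arbitrarily small positive weight, and we differentiate them at the vacuum. The outcome is a charged field of weight one, which we call a tangent current. Finally we use \eqref{hyp} to prove that tangent currents have finite index and Bose statistics, so that the Doplicher--Roberts theorem applies to them. This plan is borrowed from the approach of Shalom \cite{Sh} and Ozawa \cite{Oz} to Gromov's theorem on groups of polynomial growth, with tangent currents in the r\^ole of harmonic cocycles. The compactness needed for the limits comes from a recent theorem of Henriques and Tener \cite{HT2}.

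We do not know whether \eqref{hyp} holds for every strongly additive net. We verify it for a large family of orbifolds in Section \ref{examples}, but not for all nets of the above form. Nets which are not strongly additive, such as the Virasoro nets with $c>1$, are not treated here.

\section{Preliminaries}

\subsection{Conformal nets and the stress-energy tensor}\label{nets}

A {\bf conformal net} $(\A,U,\Omega)$ is a local, diffeomorphism covariant net on $S^1=\RR\cup\{\infty\}$, acting on a separable Hilbert space $\H$; see \cite[Section 2]{CLTW1} for the axioms. It satisfies Haag duality and the split property \cite{MTW}. It is {\bf strongly additive} if removing a point from an interval does not change the algebra generated. It is {\bf completely rational} if, in addition, the two-interval inclusion has finite index $\mu_\A$. We count the trivial net as completely rational. \emph{Throughout the paper $\A$ is strongly additive.}

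We write $\omega$ for the vacuum state, $\tau_t$ for translations and $\delta_s(x)=e^sx$ for dilations. The modular group of $\A(\RR_+)$ is $U(\delta_{-2\pi t})$. Its modular conjugation $J$ implements the reflection $r(x)=-x$, and $JU(\gamma)J=U(r\gamma r)$ up to a phase.

The stress-energy tensor is normalized so that $P=T(1)$ generates translations and $2L_0=T(1+x^2)$. Let $f$ be a real vector field which is $C^1$ and piecewise smooth on $S^1$. Then $T(f)$ is essentially self-adjoint on the smooth vectors of $L_0$, and it is bounded relative to $1+L_0$ by a constant depending only on $f$ and $c$. It is affiliated with $\A(I)$ if $f$ vanishes outside $I$, and it is bounded below if $f\ge0$ \cite{CW,FH,We}. For $f\geq0$, the symbol $\<T(f)\>_\Psi$ denotes the value of the closed quadratic form at $\Psi$, possibly $+\infty$. This value is additive in $f\ge0$, because a form sum is a self-adjoint extension of the operator sum. With ${\rm Sch}$ the Schwarzian derivative, we have \cite{FH}
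\begin{equation}\label{schw}
\<T(f)\>_{U(\gamma)\Omega}=-\frac c{24\pi}\int f\,{\rm Sch}(\gamma^{-1}),\qquad
U(\gamma)^*PU(\gamma)=T(g)+\frac c{48\pi}\int\frac{g'^2}g .
\end{equation}
In the second formula $\gamma$ is affine near $\infty$ and $g=1/\gamma'$.

\subsection{Representations}

Representations of a net act on separable Hilbert spaces. In a representation $\pi$ the local operators $\pi(U(\gamma))$ generate a positive energy representation of a central extension of the universal cover of ${\rm Diff}(S^1)$ \cite{DFK,We,He}. We write $U_\pi$ for its restriction to the cover of the M\"obius group, and $T_\pi$ for its stress-energy tensor. Intertwiners of representations therefore intertwine $U_\pi$. A vector annihilated by $L_0$ generates a copy of the vacuum representation. Every representation is a direct integral of irreducible ones \cite[Prop.~56]{KLM}.

Put $\M_\pi(I)=\pi(\A(I'))'$. By strong additivity, the relative commutant of $\pi(\A(I))\subset\M_\pi(I)$ is the commutant of $\pi$. The {\bf index} of $\pi$ is the index of this inclusion.

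\begin{lemma}\label{index}
If $\pi$ is irreducible and there is a normal conditional expectation of $\M_\pi(I)$ onto $\pi(\A(I))$, then $\pi$ has finite index. If the two-interval inclusion has a normal conditional expectation, then $\mu_\A<\infty$.
\end{lemma}
\begin{proof}
In both cases the inclusion is irreducible, and by covariance it is isomorphic to its commutant inclusion. The latter thus has a normal expectation too. The operator valued weight dual to the given expectation is a multiple of it, by irreducibility, and so it is finite.
\end{proof}

\subsection{Currents}\label{currents}

In a conformal net $\F$ the eigenspaces of $L_0$ are finite-dimensional \cite{HT2}, and they span a unitary vertex operator algebra whose smeared fields generate $\F$ \cite{HT1}. A {\bf current} is a Hermitian field $X$ of weight one. It is smeared with real functions $f$ on $S^1$, and $X_0=X(1)$ is its {\bf charge}. The currents form a finite-dimensional Lie algebra with an invariant scalar product. The unitary $e^{iX_0}$ is an inner symmetry of $\F$, and $e^{iX(f)}$ acts on $\F(I)$ as $e^{itX_0}$ if $f=t$ on $I$.

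Let $\gz$ be the space of currents with $X_0=0$, and let $n=\dim\gz$. These currents generate a subnet $\U^{\otimes n}$, which acts on $\H_\F$ by a multiple of its vacuum representation. By Haag duality and the splitting theorem of \cite{GK},
\begin{equation}\label{splitting}
\F=\U^{\otimes n}\otimes\C .
\end{equation}
Here the coset $\C$ is a conformal net in which every nonzero current has nonzero charge. It is strongly additive if $\F$ is.

\subsection{Transparent sectors and field nets}\label{transparent}

Let $I_1,\dots,I_4$ be consecutive intervals obtained by removing four points from $S^1$, and put
\[
\N=\A(I_2)\vee\A(I_4),\qquad \M=\N'=\A(I_2')\cap\A(I_4') .
\]
A unitary $u$ which transports a DHR endomorphism from $I_1$ to $I_3$ lies in $\M$. We call $\pi$ {\bf transparent} if $\pi_{I_2'}(u)=\pi_{I_4'}(u)$ for all such transporters of endomorphisms with finite index. This says that $\pi$ has trivial monodromy with every sector of finite index. It is enough to check the equality on a countable weakly dense set of transporters. Hence almost all components of a transparent direct integral are transparent.

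Let $\T_0$ be the category of transparent representations with finite index and $e^{2\pi iL_0}=1$. By the spin and statistics theorem \cite{GL} it is a symmetric tensor category with Bose statistics. Let $\T\subset\T_0$ be a full tensor subcategory, closed under conjugates, sums and subobjects, with countably many sectors. The Doplicher--Roberts construction \cite{DR,Mu} gives a local extension $\F\supset\A$, the {\bf field net} of $\T$, with the following properties.
\begin{itemize}
\item The group $G$ of inner symmetries of $\F$ which fix $\A$ pointwise is compact, and $\A=\F^G$.
\item $\H_\F=\bigoplus_\sigma V_\sigma\otimes\H_\sigma$, where $\sigma$ runs over the sectors of $\T$, and $\sigma\mapsto V_\sigma$ identifies $\T$ with the representation category of $G$.
\item $\F(I)$ is generated by $\A(I)$ and multiplets of isometries $\psi_i$ with $\sum_i\psi_i\psi_i^*=1$ and $\psi_ia=\sigma(a)\psi_i$. Here $\sigma\in\T$ may be localized in any prescribed subinterval of $I$.
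\end{itemize}
The last property shows that $\F$ is strongly additive, and diffeomorphism covariant with the stress-energy tensor of $\A$.

Only finitely many sectors of $\T_0$ can have a given lowest weight. Otherwise countably many of them would give a field net with an infinite-dimensional eigenspace of $L_0$. In particular $\T_0$ has countably many sectors.

\subsection{KMS states}\label{kmsprel}

A {\bf KMS state} of a net is a KMS state of its quasi-local $C^*$-algebra on $\RR$. Unless we say otherwise, the dynamics is $\Ad U(\tau_t)$, also written $\tau_t$. By dilation covariance we may fix the inverse temperature to be $1$. KMS states are locally normal and decompose into primary ones. We use the following results.
\begin{enumerate}
\item[(K1)] Every conformal net has the geometric KMS state $\geo$. It is primary and invariant under inner symmetries. A completely rational net has no other KMS state \cite{CLTW1}.
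\item[(K2)] The primary KMS states of $\U$ are the compositions of $\geo$ with the automorphisms which shift the current by a constant \cite{CLTW2}.
\item[(K3)] If $\A=\F^G$ with $G$ compact, then every primary KMS state of $\A$ extends to a primary state of $\F$ which is KMS w.r.t.\ $\tau_t\circ\Ad g_t$, for some one-parameter subgroup $g_t$ of $G$ \cite{CLTW2}.
\end{enumerate}

\subsection{Mutual information}

By the split property $\N\cong\A(I_2)\otimes\A(I_4)$. The {\bf mutual information} $m(\ell)$ is the relative entropy $S(\omega\|\omega\otimes\omega)$ on $\N$, where $\ell$ is the invariant \eqref{ell} of the pair $I_2,I_4$. We say that $\A$ has {\bf logarithmic defect} if $m(\ell)$ is finite for all $\ell$ and
\[
\liminf_{\ell\to\infty}\ \frac{\frac c6\ell-m(\ell)}{\log\ell}<\infty .
\]
Since $m$ is increasing, this follows from \eqref{hyp}.

\section{The two-interval representation and its energy}\label{twointerval}

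For $\frac12\le b<1$ we take
\[
I_1=\RR_-,\qquad I_2=(0,b),\qquad I_3=(b,1/b),\qquad I_4=(1/b,\infty),
\]
so that $e^{-\ell}=1-b^2$. Let $J_\M$ be the modular conjugation of $(\M,\Omega)$. Define on $\H$
\[
\lambda(a)=a\quad(a\in\A(\RR_-)),\qquad \lambda(a)=J_\M JaJJ_\M\quad(a\in\A(\RR_+)).
\]
The whole configuration is symmetric under the reflection $x\mapsto1/x$, which is implemented by $J_{(-1,1)}$ and exchanges $0$ with $\infty$.

\begin{lemma}\label{lambda}
$\lambda$ extends to a representation of $\A$.
\end{lemma}
\begin{proof}
Let $R>1$. The split property gives a unitary $W_0:\H\to\H\otimes\H$ with $W_0aa'=(a\otimes a')W_0$ for $a\in\A(-R,1)$ and $a'\in\A(I_4)$. Choose a diffeomorphism $\kappa$ which is the identity on $(-R,b/2)$, maps $I_2$ onto $\RR_+$, and is M\"obius near $b$. Then $W_1=(U(\kappa)\otimes1)W_0$ carries $\N$ and $\M$ to
\[
\tilde\N=\A(\RR_+)\otimes\A(I_4),\qquad\tilde\M=\A(\RR_-)\otimes\A(I_4'),
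\]
and it carries $a\in\A(-R,b/2)$ to $a\otimes1$.

Put $\Psi=W_1\Omega$. Let $\Psi_\M$ and $\Psi_\N$ be the vectors in the natural cone of $\Omega\otimes\Omega$ which give the same states as $\Psi$ on $\tilde\M$ and on $\tilde\N$, respectively. Then $\Psi_\M=w\Psi$ for a unitary $w\in\tilde\N$. The unitary $W=wW_1$ satisfies $W\Omega=\Psi_\M$ and $WJ_\M W^*=J\otimes J_{I_4}$. Therefore
\begin{equation}\label{local}
\lambda(a)=W^*(a\otimes1)W
\end{equation}
on $\A(-R,0)$ and on $\A(0,R)$. This formula extends $\lambda$ normally to $\A(-R,R)$. By symmetry $\lambda$ also extends across $\infty$. By strong additivity the extensions are compatible, and they commute on disjoint intervals. Such a family on an open cover defines a representation \cite[Lemma 1.9]{BDH}.
\end{proof}

We keep the notation of this proof. Fix $s>0$ and a diffeomorphism $\gamma$ with compact support in $\RR_+$ which equals $\delta_s$ near $e^{-s}$. The next lemma shows that $\lambda$ measures how well $U(\gamma)$ can be approximated from $\N$.

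\begin{lemma}\label{folner}
For $b$ close to $1$ there is a unitary $u\in\N$ with
\[
\|u\Omega-U(\gamma)\Omega\|^2=2-2|\<\Omega,U_\lambda(\delta_s)\Omega\>| .
\]
This quantity tends to $0$ as $b\to1$. It is at most $C\<L_0^\lambda\>_\Omega$, where $C$ depends only on $s$.
\end{lemma}
\begin{proof}
The diffeomorphism $\delta_s\gamma^{-1}$ equals $\delta_s$ on $I_1$ and the identity on $I_3$. So it induces an automorphism $\alpha$ of $\M$. Let $U_\alpha$ be the standard implementation of $\alpha$.

Write $\delta_s=\gamma_0\gamma_\infty\gamma_-\gamma_+$. Here $\gamma_0$ and $\gamma_\infty$ commute with $r$ and are supported in $|x|<\frac14$ and $|x|>4$, while $\gamma_-$ is supported in $\RR_-$ and $\gamma_+=r\gamma_-r$. Diffeomorphisms supported in $I_2$ or $I_4$ act trivially on $\M$, so $\alpha=\Ad U(\gamma_0\gamma_\infty\gamma_-)$.

If a diffeomorphism preserves $\RR_-$ and commutes with $r$, its representative is, up to a phase, the standard implementation of its action on $\A(\RR_-)$. Indeed the two unitaries act in the same way on this factor and on its commutant. By \eqref{local}, the standard implementation of $\Ad U(\gamma_0)$ on $\M$ is thus $\lambda(U(\gamma_0))$ up to a phase, and likewise for $\gamma_\infty$. That of the inner automorphism $\Ad U(\gamma_-)$ is $U(\gamma_-)J_\M U(\gamma_-)J_\M$, which is $\lambda(U(\gamma_-))\lambda(U(\gamma_+))$ up to a phase. Hence $U_\alpha$ is a multiple of $U_\lambda(\delta_s)$, and $\<\Omega,U_\alpha\Omega\>=|\<\Omega,U_\lambda(\delta_s)\Omega\>|$.

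The vectors $U(\gamma)\Omega$ and $U_\alpha^*\Omega$ are cyclic for $\M$ and both give the state $\omega\circ\alpha$. So $U(\gamma)\Omega=uU_\alpha^*\Omega$ for a unitary $u\in\N$, and the formula follows.

By the Powers--St\o rmer inequality the quantity is at most $\|\omega\circ\alpha-\omega\|$, the norm being taken on $\M$. As $b\to1$ the algebras $\N$ increase and generate $\A(\RR_+)$. Thus $U(\gamma)$ is a strong limit of their unitaries, and this norm tends to $0$.

Finally, let $D$ be the generator of dilations. On the spectral subspace $L_0\le1$ we have $\|D\Phi\|^2\le C\<L_0\>_\Phi$, and on its complement $\|\Phi\|^2\le\<L_0\>_\Phi$. This bounds $\|(U_\lambda(\delta_s)-1)\Omega\|^2$ as required.
\end{proof}

We shall need an inequality of Beurling--Deny type, cf.\ \cite{Ci}. Consider a von Neumann algebra $\M$ in standard form, with commutant $\N$. For a vector $\Phi$, let $\Phi_\M$ and $\Phi_\N$ be its two representatives in the natural cone, as above. Suppose that a bounded operator $\Gamma$ preserves the cone, and that its amplification preserves the cone of $M_2(\M)$. Then
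\begin{equation}\label{BD}
\<\Phi_\M,\Gamma\Psi_\M\>+\<\Phi_\N,\Gamma\Psi_\N\>\ge2\,{\rm Re}\<\Phi,\Gamma\Psi\> .
\end{equation}
To see this, pair the positive matrices
$\left(\begin{smallmatrix}\Phi_\M&-\Phi\\-J_\M\Phi&\Phi_\N\end{smallmatrix}\right)$ and
$\Gamma\left(\begin{smallmatrix}\Psi_\M&\Psi\\J_\M\Psi&\Psi_\N\end{smallmatrix}\right)$.

\begin{proposition}\label{energy}
The energy $\<L_0^\lambda\>_\Omega$ is bounded uniformly in $b$. If $m$ is finite, then $m$ is locally Lipschitz and, wherever it is differentiable,
\[
\pi\<L_0^\lambda\>_\Omega\le\frac c{6b}-b\,m'(\ell).
\]
\end{proposition}
\begin{proof}
Let $0\le\chi\le1$ be smooth, even, supported in $(-\frac14,\frac14)$ and equal to $1$ near $0$. The vector field $1+x^2$ is the sum of $\chi$, its mirror image $x^2\chi(1/x)$, and two non-negative $C^1$ fields which vanish outside $\RR_-$ and $\RR_+$. The vector $\Omega$ gives the vacuum state on each of $\lambda(\A(\RR_\pm))$, so the last two fields contribute nothing. By symmetry and \eqref{local},
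\[
\<L_0^\lambda\>_\Omega=\<T(\chi)\otimes1\>_{\Psi_\M}.
\]

Let $\Delta$ be the modular operator of $\A(\RR_-)$. By \cite{BDL} we have $e^{-tL_0}\Delta^{1/4}a\Omega=\Delta^{1/4}\beta_t(a)\Omega$, where $\beta_t$ is the endomorphism of $\A(\RR_-)$ given by a M\"obius map that shrinks $\RR_-$. So $e^{-tL_0}\otimes1$ preserves the natural cone of the tensor product of $\A(\RR_-)$ with any other algebra. If $g$ is a strictly positive even vector field, then $T(g)$ is conjugate to a positive multiple of $L_0$ plus a constant, by a diffeomorphism which commutes with $r$ and preserves $\RR_-$. Hence $e^{-tT(g)}$ has the same property. By strong resolvent convergence, so has $e^{-tT(\chi)}$.

Apply \eqref{BD} with $\Phi=\Psi$ and $\Gamma=e^{-tT(\chi)}\otimes1$, and differentiate at $t=0$. Since $\<T(\chi)\otimes1\>_\Psi=\<T(\chi)\>_\Omega=0$, we find that both forms are finite and
\begin{equation}\label{shock}
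\<L_0^\lambda\>_\Omega\le-\<T(\chi)\otimes1\>_{\Psi_\N}.
\end{equation}
The first claim follows because $T(\chi)$ is bounded below.

On $\A(\RR_+)\otimes1$ the vector $\Psi_\N$ gives the same state as $U(\kappa)\Omega$. Put $\rho=1/(b-\kappa^{-1})$ and $q=\rho''/\rho'$. Then $\rho$ is affine near $+\infty$, $q(0)=2/b$, and ${\rm Sch}(\kappa^{-1})=q'-q^2/2$ vanishes on the support of $\chi$. As $\Psi_\N$ is invariant under the modular conjugation, the two half-lines contribute equally to its energy. So \eqref{schw} gives
\begin{equation}\label{P}
\pi\<P\otimes1\>_{\Psi_\N}=\pi\<T(\chi)\otimes1\>_{\Psi_\N}+\frac c{6b}+\frac c{24}\int_0^\infty q^2 .
\end{equation}

Let $\Sigma(a)$ be the entropy of $\Psi_\N$ relative to $\Omega\otimes\Omega$ on $\A(a,\infty)\otimes\A(I_4)$. Let $\bar\Sigma(a)$ be the same quantity on the commutant. Then $\bar\Sigma(a)=\Sigma(-a)$. The entropy relative to a product state is the mutual information plus the relative entropies of the marginals \cite{OP}. With the formula of \cite{Ho,Pa} for the relative entropy of a diffeomorphism excitation, we get
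\begin{equation}\label{Sigma}
\Sigma(a)=m\big(\ell+\log(1-ab)\big)+\frac c{24}\int_a^\infty(x-a)\,q(x)^2\,dx,\qquad 0\le a<b/2 .
\end{equation}

We now use the theorem of Ceyhan and Faulkner on half-sided modular inclusions \cite{CF}, see also \cite{HL}. It applies since $\<P\otimes1\>_{\Psi_\N}$, $\Sigma(0)$ and $\bar\Sigma(0)$ are finite. It states that $\Sigma$ is finite and convex on $\RR$, and that
\[
\Sigma(0)-\Sigma(a)+\bar\Sigma(a)-\bar\Sigma(0)=2\pi a\<P\otimes1\>_{\Psi_\N}.
\]
In particular $m$ is locally Lipschitz. The left-hand side equals $\Sigma(-a)-\Sigma(a)$, which is at least $2(\Sigma(0)-\Sigma(a))$ by convexity. Letting $a\downarrow0$ in \eqref{Sigma}, we obtain
\[
\pi\<P\otimes1\>_{\Psi_\N}\ge b\,m'(\ell)+\frac c{24}\int_0^\infty q^2 .
\]
Together with \eqref{shock} and \eqref{P} this is the second claim.
\end{proof}

\begin{corollary}\label{rate}
If $\A$ has logarithmic defect, then along some sequence $\ell\to\infty$ the unitaries of Lemma \ref{folner} satisfy $\|u\Omega-U(\gamma)\Omega\|=O(\ell^{-1/2})$.
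\end{corollary}
\begin{proof}
If $\ell(\frac c6-m'(\ell))$ tended to $+\infty$, integration would contradict the hypothesis. Now use Proposition \ref{energy} and $1-b^2=e^{-\ell}$.
\end{proof}

The next consequence needs no assumption on $m$.

\begin{corollary}\label{small}
If $\A$ is not completely rational, it has irreducible representations whose lowest weights are positive and arbitrarily small.
\end{corollary}
\begin{proof}
Suppose first that $L_0^\lambda$ has a kernel. Then an isometry $V$ intertwines the vacuum representation with $\lambda$. Since $\M$ commutes with $\lambda(\A(\RR_+))$, the map $E=V^*\cdot V$ is a normal conditional expectation of $\M$ onto $\A(I_1)$. Its support lies in $\A(I_1)'\cap\M=\A(I_3)$. This is a type III factor, so we can make $E$ faithful by composing it with $\Ad w$ for an isometry $w\in\A(I_3)$. The modular group of $\omega\circ E$ preserves $\A(I_1)$, hence also $\A(I_3)$. By Takesaki's theorem there is a normal expectation onto $\A(I_1)\vee\A(I_3)$. Then $\mu_\A<\infty$ by Lemma \ref{index}, which is excluded.

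Suppose next that $L_0^\lambda\ge h_0>0$ for all $b$. Between eigenvectors of $L_0$ with eigenvalues in $[h_0,E]$, the matrix coefficients of $\delta_s$ tend to $0$ as $s\to\infty$. This is uniform over the irreducible M\"obius representations with lowest weight in $[h_0,E]$. By the uniform energy bound, there is therefore an $s$ with $|\<\Omega,U_\lambda(\delta_s)\Omega\>|\le\frac12$ for all $b$. This contradicts Lemma \ref{folner}.

So for every $h_0>0$ some $\lambda$ has a nonzero spectral projection for $(0,h_0)$. Disintegrate it. In an irreducible component $e^{2\pi iL_0}$ is a scalar, and a non-null set of components has lowest weight in $(0,h_0)$.
\end{proof}

\section{Tangent currents}

\subsection{Localized charged vectors}

A {\bf PCT operator} for a representation $\pi$ is an antiunitary involution $\Theta$ with $\Theta\pi(a)\Theta=\pi(JaJ)$. It satisfies $\Theta U_\pi(g)\Theta=U_\pi(rgr)$. The direct sum of any representation with its conjugate has one.

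Given $\Theta$, put $\Delta_\pi^{it}=U_\pi(\delta_{-2\pi t})$ and $S_{\RR_+}=\Theta\Delta_\pi^{1/2}$. Transporting along paths of M\"obius maps which keep the interval inside $\RR$, we define $S_I$ for all $I\subset\RR$. Let $\K(I)$ be the real subspace of fixed vectors of $S_I$. By positivity of the energy, $\K(I)$ increases with $I$ \cite{BGL}. If $e^{2\pi iL_0}=1$, these objects are defined for all intervals of $S^1$ and $S_{I'}=S_I^*$.

Let $\B(I)$ be the space of bounded operators $L:\H\to\H_\pi$ with $La=\pi(a)L$ for all $a\in\A(I')$.

\begin{lemma}\label{bounded}
The space $\K(I)\cap\B(I)\Omega$ is dense in $\K(I)$. If $L\in\B(I)$ and $L\Omega\in\K(I)$, then
\begin{equation}\label{S}
S_I\,\pi(a)L\Omega=La^*\Omega,\qquad a\in\A(I).
\end{equation}
\end{lemma}
\begin{proof}
We may take $I=\RR_+$. The space $\B(I)\Omega$ is dense, since $\B(I)$ contains a unitary. Let $v\in\B(I)\Omega$, and put $\psi=\omega+\<v,\pi(\cdot)v\>$ on $\A(I)$. Let $e=\int g(t)(D\omega:D\psi)_t\,dt$, with $g$ a Gaussian density. Shifting the contour by $i/2$ gives $e\psi^{1/2}=\omega^{1/2}e'$ in $L^2(\A(I))$, with $e'\in\A(I)$. Hence $\|\pi(ae)v\|\le\|e'\|\,\|a\Omega\|$ for $a\in\A(I)$, that is, $\pi(e)v\in\B(I')\Omega$. Moreover $e\to1$ strongly as $g$ concentrates at $0$.

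Thus $\B(I)\Omega\cap\B(I')\Omega$ is dense. It is invariant under $\Theta$ and $\Delta_\pi^{it}$. Its Gaussian averages over $\Delta_\pi^{it}$ and their complex translates stay in it, and they span an $S_I$-invariant core for $S_I$. Applying $1+S_I$ to this core proves the first claim.

Let $\sigma$ be the modular group of $\A(I)$. For analytic $a$,
\[
S_I\pi(a)L\Omega=\pi(J\sigma_{-i/2}(a)J)L\Omega=LJ\sigma_{-i/2}(a)\Omega=La^*\Omega .
\]
The general case follows since $S_I$ is closed.
\end{proof}

Let $\xi=\Theta\xi$ be a lowest weight unit vector of weight $h>0$. For $f\in C_c^\infty(\RR,\RR)$ put $\hat f(p)=\int f(x)e^{ipx}dx$ and
\[
\xi(f)=2^{-h}e^{-i\pi h/2}\hat f(P)e^P\xi,\qquad
\|\xi(f)\|^2=\frac1{\Gamma(2h)}\int_0^\infty|\hat f(p)|^2p^{2h-1}dp .
\]
This is the usual realization of the lowest weight representation by a smeared field. We have $U_\pi(g)^*\xi(f)=\xi(g'^{\,1-h}f\circ g)$ along paths which keep the support inside $\RR$. Continuing $\delta_s$ to $s=i\pi$ shows that $\xi(f)\in\K(\RR_+)$ if $f$ is supported in $\RR_+$. By covariance, $\xi(f)\in\K(I)$ if $f$ is supported in $I$. As $h\to0$ the norm of $\xi(f)$ stays bounded, and it is $O(\sqrt h)$ if $\int f=0$.

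\subsection{Differentiation at the vacuum}

Let $(\pi_n,\Theta_n,\xi_n)$ be as above, with weights $0<h_n\to0$. Consider the ultraproduct of the Hilbert spaces along a free ultrafilter. Let $\H_c$ be the closed span of the classes of sequences $(\Phi_n)$ for which $\|(1+L_0)\Phi_n\|$ is bounded.

By Proposition \ref{tight}, vectors of $\H_c$ give normal functionals on every $\A(I)$. The space $\H_c$ is invariant under local operators smeared over small rotations, since these have uniformly bounded commutators with $L_0$. By normality it is invariant under all local operators. So $\A$ acts locally normally on $\H_c$. The M\"obius representation and a PCT operator $\Theta$ act componentwise. The vector $(\xi_n)$ is annihilated by $L_0$.

For $f\in C_c^\infty(\RR,\RR)$ define
\[
j(f)=\Big(\frac{\xi_n(f')}{\sqrt{2h_n}}\Big)_n,\qquad\|j(f)\|^2=\int_0^\infty p\,|\hat f(p)|^2dp .
\]
Observe that
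\begin{equation}\label{Oh}
g'^{\,1-h}f'\circ g=(f\circ g)'+O(h)
\end{equation}
in the test function topology, and that the error disappears after division by $\sqrt h$. Applied to infinitesimal rotations, this shows that $j(f)\in\H_c$. It also gives $U_\pi(g)^*j(f)=j(f\circ g)$. Thus $j$ spans a copy of the M\"obius representation of lowest weight one, and it extends covariantly to $C^\infty(S^1,\RR)/\RR$.

Let $\pi$ be the subrepresentation generated by the vectors $j(f)$. It is $\Theta$-invariant, and $e^{2\pi iL_0}=1$ on it. We call $(\pi,\Theta,j)$ a {\bf tangent current} of $\A$. By Corollary \ref{small}, tangent currents exist whenever $\A$ is not completely rational.

Part (2) of the next proposition expresses that the total charge of $j$ commutes with $\A$. It does so without defining $j(f)$ as an operator.

\begin{proposition}\label{tangent}
Let $(\pi,\Theta,j)$ be a tangent current.
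\begin{enumerate}
\item[(1)] $\pi$ is transparent.
\item[(2)] Let $f$ be compactly supported in an interval $I$, and let $f'$ be supported in finitely many disjoint intervals $K_i\Subset I$. Let $\gamma$ be a diffeomorphism supported in $I$ which is M\"obius on each $\gamma^{-1}K_i$. Let $a\in\A(I)$ be a product of operators localized in intervals disjoint from all $K_i$. Then, with $y=U(\gamma)^*a$,
\begin{equation}\label{C}
S_I\,\pi(y)j(f)=\pi(y)^*j(f\circ\gamma).
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $\sigma$ be an irreducible endomorphism of finite dimension $d$ localized in $I_1$, and let $u$ transport it to $I_3$. Let $R\in{\rm Hom}(\id,\bar\sigma\sigma)$ and $\bar R\in{\rm Hom}(\id,\sigma\bar\sigma)$ be isometries in $\A(I_1)$ with $\sigma(R^*)\bar R=1/d$. Following \cite{FRS}, in any representation put
\[
Z=\pi_{I_2'}(u\bar R)^*\,\pi_{I_4'}(u\bar R).
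\]
The intertwining relations show that $Z$ commutes with each $\pi(\A(I_k))$. By strong additivity it commutes with the whole representation, and so with the M\"obius group.

In the vacuum representation $Z=1$. Since $(\xi_n)$ is a vacuum vector, $\|(Z-1)\xi_n\|\to0$ along the ultrafilter. Now $(Z-1)\xi_n$ is again a lowest weight vector of weight $h_n$, so
\[
\|(Z-1)\xi_n(f')\|=\|(Z-1)\xi_n\|\,\|\xi_n(f')\| .
\]
Therefore $Zj(f)=j(f)$, and $Z=1$ on $\H_\pi$. The two isometries in the definition of $Z$ then coincide. As $u=d\,R^*u\bar R$, we get $\pi_{I_2'}(u)=\pi_{I_4'}(u)$.

(2) By covariance we may assume $I\Subset\RR$. Write $f'=\sum f_i$, with $f_i$ supported in $K_i$. Let $g_i$ be the element of the cover of the M\"obius group which agrees with $\gamma$ on $\gamma^{-1}K_i$. We first work in $\pi_n$.

Let $L\in\B(K_i)$. It intertwines $a^*$, and it intertwines the representative of $\gamma g_i^{-1}$, which is supported in $K_i'$. Hence
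\[
Ly^*=\pi_n(y)^*\,U_{\pi_n}(g_i)^*LU(g_i).
\]
By Lemma \ref{bounded} we obtain $S_I\pi_n(y)v=\pi_n(y)^*U_{\pi_n}(g_i)^*v$, first for $v\in\K(K_i)\cap\B(K_i)\Omega$ and then for all $v\in\K(K_i)$. Take $v=\xi_n(f_i)/\sqrt{2h_n}$, sum over $i$, and use \eqref{Oh}. The resulting relation passes to the ultraproduct. Indeed $S_I\Phi=\Phi'$ is equivalent to an identity between Gaussian averages of $\Phi$ and $\Phi'$ over the dilations of $I$, and these averages act componentwise on $\H_c$.
\end{proof}

\subsection{Finiteness of the index}\label{finiteness}

This is the only step which uses the hypothesis on the mutual information.

\begin{proposition}\label{expectation}
Let $\A$ have logarithmic defect. Let $\pi$ be a representation with a PCT operator and $e^{2\pi iL_0}=1$. Let $j\neq0$ be a M\"obius covariant map as above which satisfies \eqref{C}. Then there is a normal conditional expectation of $\M_\pi(I)$ onto $\pi(\A(I))$, not necessarily faithful.
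\end{proposition}
\begin{proof}
We use $\N$, $s$ and $\gamma$ from Section \ref{twointerval}. Let $\vartheta$ be a smooth function equal to $0$ for $x\le-\frac14$ and to $1$ for $x\ge\frac14$. Put
\begin{equation}\label{plateau}
f_\ell(x)=\vartheta(x+1)-\vartheta(e^\ell(x-1)).
\end{equation}
Then $f_\ell=1$ on $I_2$ and $f_\ell=0$ on $I_4$. The vectors $j(f_\ell)$ and $j(f_\ell\circ\gamma)$ have norm $O(\sqrt\ell)$. Moreover $f_\ell-f_\ell\circ\gamma$ converges in $L^1$ to the indicator function of $[e^{-s},1]$.

\emph{Choice of a test vector.} Let $I_0=(-3,-2)$. For functions with disjoint supports, $\<j(g),j(f)\>$ is a nonzero multiple of $\iint g(x)f(y)(x-y)^{-2}dx\,dy$. The projection of any $v\in\K(I_0)$ onto the span of $j$ has the form $j(g_v)$, with $g_v$ a real $H^{1/2}$ function vanishing outside $I_0$. The map $v\mapsto g_v$ is continuous into $L^1$. So if $v$ is close to $j(g)$, where $g\ge0$ is nonzero with compact support in $I_0$, then
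\begin{equation}\label{nonzero}
\lim_{\ell\to\infty}\<v,j(f_\ell-f_\ell\circ\gamma)\>\ne0 .
\end{equation}
By Lemma \ref{bounded} we can take $v=L\Omega$ with $L\in\B(I_0)$. Starting from a smaller interval and averaging over the M\"obius group, we can also make $g\mapsto U_\pi(g)LU(g)^*$ norm continuous.

\emph{A lower bound.} Put $\zeta=L^*j(f_\ell)$ and $\zeta'=L^*j(f_\ell\circ\gamma)$. Apply \eqref{C} with $I=I_0'$ and $a=a_2a_4$, where $a_k\in\A(I_k)$, and pair it with $v=S_I^*v$. Since $L$ intertwines $\A(I_0')$, we get
\[
\<a^*U(\gamma)\Omega,\zeta\>=\<\zeta',U(\gamma)^*a\Omega\> .
\]
Both sides are linear and weakly continuous in $a$, so this holds for all $a\in\N$. Take for $a$ the unitary $u$ of Lemma \ref{folner}. As $\<\Omega,\zeta'\>$ is real, we find
\begin{equation}\label{key}
|\<v,j(f_\ell-f_\ell\circ\gamma)\>|\le\|u\Omega-U(\gamma)\Omega\|\,\big(\|\zeta\|+\|\zeta'\|\big).
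\end{equation}
By \eqref{nonzero} and Corollary \ref{rate}, along a sequence $\ell\to\infty$ one of the bounded families
\[
\eta_\ell=j(f_\ell)/\sqrt\ell\qquad\text{or}\qquad\eta_\ell=j(f_\ell\circ\gamma)/\sqrt\ell
\]
satisfies $\inf\|L^*\eta_\ell\|>0$.

\emph{The limit functional.} Let $p$ be the point where the corresponding test function develops its jump, so $p=1$ or $p=e^{-s}$. A M\"obius map $g$ which fixes $p$ changes this function by a fixed smooth function plus a bump of width $O(e^{-\ell})$. The change is bounded in $H^{1/2}$, so $\|(U_\pi(g)-1)\eta_\ell\|\to0$. Also $\int(x-p)^2f'(x)^2dx$ stays bounded for these test functions $f$. Move $p$ to $\infty$ by a M\"obius map. Then $\eta_\ell$ is asymptotically dilation invariant, and $\<P\>_{\eta_\ell}\to0$.

Let $\psi$ be a weak limit point of the vector functionals of $\eta_\ell$ on the $C^*$-algebra $\mathfrak M$ generated by the $\M_\pi(I)$, $I\Subset\RR$. It is dilation invariant and $\psi(LL^*)>0$. The vectors $L^*\eta_\ell$ have equicontinuous orbits under translations, so their spectral measures for $P$ are tight. By Proposition \ref{tight}, the functional $a\mapsto\psi(LaL^*)$ is normal on every $\A(I)$.

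Let $\Psi$ be the GNS vector of $\psi$. Since $L^*\M_\pi(I)L\subset\A(I)$ for $I\supset I_0$, the nonzero vector $LL^*\Psi$ gives a locally normal functional on $\mathfrak M$. So the largest locally normal subrepresentation of the GNS representation is nonzero. Projecting $\Psi$ onto it and normalizing, we obtain a locally normal, dilation invariant state $\psi_0$ of $\mathfrak M$.

The state $\psi_0\circ\pi$ is the vacuum, by \cite[Lemma 4.4]{CLTW1}. Hence there is an isometry $V$ from $\H$ into the GNS space of $\psi_0$ which intertwines all $\A(I)$, $I\Subset\RR$. For $z\in\M_\pi(I)$, the operator $V^*zV$ commutes with the algebras of bounded intervals disjoint from $I$. By strong additivity and Haag duality it lies in $\A(I)$. Thus $z\mapsto\pi(V^*zV)$ is a normal conditional expectation.
\end{proof}

\begin{theorem}\label{finite}
Let $\A$ have logarithmic defect. Then the representation of every tangent current is a direct sum of sectors in $\T_0$.
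\end{theorem}
\begin{proof}
Let $\pi'$ be the complement in $\pi$ of the sum of all subrepresentations in $\T_0$. Its projection is central and commutes with $\Theta$. So the component $j'$ of $j$ in $\pi'$ satisfies \eqref{C}. Suppose $\pi'\ne0$. Then $j'\ne0$, and Proposition \ref{expectation} gives a normal expectation $E$. The support of $E$ defines a nonzero subrepresentation $\pi''$ of $\pi'$ on which $E$ is faithful.

Disintegrate $\pi''=\int^\oplus\pi_z$ into irreducibles, and restrict $E$ to $\int^\oplus\M_{\pi_z}(I)$. On this algebra the modular group of $\omega\circ E$ is decomposable and preserves $\pi''(\A(I))$. By Takesaki's theorem almost every $\pi_z$ admits a normal expectation, and so has finite index by Lemma \ref{index}. By Proposition \ref{tangent}(1), almost every $\pi_z$ lies in $\T_0$. But $\T_0$ has countably many sectors. So one of them occurs on a non-null set, and it is contained in $\pi'$. This is a contradiction.
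\end{proof}

\begin{rem}
The inequality \eqref{key} holds without the hypothesis on $m$, and always $\|\zeta\|+\|\zeta'\|=O(\sqrt\ell)$. Suppose that $\A$ is not completely rational and $m$ is finite. By Lemma \ref{folner} and Proposition \ref{energy}, there is then $k>0$ with $m(\ell)\le\frac c6\ell-k\log\ell$ for large $\ell$. So a logarithmic correction is the smallest one a non-rational net can have.
\end{rem}

\section{Structure and classification results}

\subsection{The gauge group}

\begin{lemma}\label{neutral}
Let $(\pi,\Theta,j)$ be a tangent current of $\A$. Let $\F\supset\A$ be a conformal net with the same stress-energy tensor, and let $V:\H_\pi\to\H_\F$ intertwine $\A$. Then $Vj(f)=X(f)\Omega+iY(f)\Omega$, where $X$ and $Y$ are currents of $\F$ whose charges commute with $\A$.
\end{lemma}
\begin{proof}
The operator $J_\F V\Theta$ is also an intertwiner. Taking real and imaginary parts, we may assume $J_\F V=V\Theta$. Then $V$ intertwines $S_I$ with the Tomita operator of $\F(I)$, and $Vj(f)=X(f)\Omega$ for a current $X$.

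Let $f$ be supported in $I$ and equal to $1$ on a subinterval $K$. Let $a\in\A(K)$ and $a'\in\F(I')$. By \eqref{C} with $\gamma=\id$,
\[
\<\Omega,a'aX(f)\Omega\>=\<X(f)\Omega,a'a\Omega\> .
\]
So the function $\omega(e^{itX(f)}a'ae^{-itX(f)})=\<a'^*\Omega,e^{itX_0}a\Omega\>$ has zero derivative at $t=0$. Hence $X_0a\Omega=0$ whenever $a\Omega$ is a smooth vector. Such vectors are dense in the vacuum subspace of $\A$. Thus $e^{itX_0}$ fixes this subspace pointwise, and therefore it fixes $\A$.
\end{proof}

Let $\A$ have logarithmic defect. Let $\T\subset\T_0$ be generated by all sectors which occur in tangent currents of $\A$. Let $\F$ be its field net and $G$ its gauge group. Denote by $\gv$ the space of currents of $\F$ whose charges commute with $\A$.

\begin{theorem}\label{structure}
Let $\A$ be a strongly additive conformal net with logarithmic defect. Then
\[
\A=\F^G,\qquad\F=\U^{\otimes n}\otimes\C,
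\]
where $0\le n\le c$ and $\C$ is completely rational. The group $G$ acts faithfully on $\gv$, and so it is a compact Lie group.
\end{theorem}
\begin{proof}
Let $\sigma$ occur in a tangent current $(\pi,\Theta,j)$. As $j$ generates $\pi$, there is an intertwiner $V:\H_\pi\to V_\sigma\otimes\H_\sigma$ with $Vj\ne0$. By Lemma \ref{neutral}, the complexification of $\gv$ contains $V_\sigma$. These representations generate the representation category of $G$. Hence $G$ acts faithfully on the finite-dimensional space $\gv$.

Decompose $\F$ as in \eqref{splitting}, and suppose that $\C$ is not completely rational. It is strongly additive, so it has a tangent current $(\pi,\Theta,j)$, built from a sequence $(\pi_k,\xi_k)$. Let $\pi_0$ be the vacuum representation of $\U^{\otimes n}$. The representations $\pi_0\otimes\pi_k$ of $\F$, restricted to $\A$, together with the vectors $\Omega\otimes\xi_k$, define a tangent current of $\A$. It is $\Omega\otimes j$, inside $(\pi_0\otimes\pi)|_\A$. By Theorem \ref{finite} and the definition of $\T$, it generates under $\A$ a direct sum of sectors in $\T$.

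We claim that a representation $\tilde\pi$ of $\F$ contains the vacuum representation as soon as $\tilde\pi|_\A$ contains some $\sigma\in\T$. Let $w$ be an isometry intertwining $\sigma$ with $\tilde\pi|_\A$. Let $\bar\psi_i$ be a multiplet for $\bar\sigma$, and let $\bar R\in{\rm Hom}(\id,\sigma\bar\sigma)$ be an isometry. The operators $\tilde\pi(\bar\psi_i)^*w\bar R$ intertwine the vacuum representation of $\A$ with $\tilde\pi|_\A$, and they are not all zero. So $\tilde\pi$ has a vector annihilated by $L_0$, which proves the claim.

It follows that $\Omega\otimes j$ lies in a multiple of the vacuum representation of $\F$. Hence $j$ lies in a multiple of the vacuum representation of $\C$. Apply Lemma \ref{neutral} to the trivial inclusion $\C\subset\C$. It gives a nonzero current of $\C$ with zero charge, which contradicts \eqref{splitting}.
\end{proof}

\begin{corollary}
The central charge of such a net is rational.
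\end{corollary}
\begin{proof}
We have $c=n+c_\C$. The flip orbifold of $\C\otimes\C$ is completely rational and has a twisted sector of lowest weight $c_\C/16$ \cite{LX04}. The twists of a modular category are roots of unity \cite{Va}.
\end{proof}

\subsection{Classification of KMS states}

For a current $X$ of $\F$, define an automorphism $\gamma_X$ of the quasi-local algebra by $\gamma_X=\Ad e^{iX(f)}$ on $\F(I)$, where $f(x)=x$ on $I\Subset\RR$. Then
\begin{equation}\label{twist}
\gamma_X^{-1}\circ\tau_t\circ\gamma_X=\tau_t\circ\Ad e^{-itX_0}.
\end{equation}
We call $\varphi_X=\geo\circ\gamma_X$ the geometric state with {\bf chemical potential} $X$.

\begin{theorem}\label{kms}
Let $\A$ be a strongly additive conformal net with logarithmic defect. Then $X\mapsto\varphi_X|_\A$ induces a bijection from $\gv/G$ onto the set of primary KMS states of $\A$. There is a subspace of $\gv$ of dimension at most $c$ which meets every orbit.
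\end{theorem}
\begin{proof}
\emph{The states are primary KMS states.} For $X\in\gv$ the two sides of \eqref{twist} restrict to $\tau_t$ on $\A$. So $\varphi_X|_\A$ is a KMS state. The state $\varphi_X$ is factorial on $\F$, hence clustering by locality. Its restriction is therefore extremal among translation invariant states, and so it is primary.

\emph{Injectivity.} We have $\varphi_X\circ\Ad g=\varphi_{g^{-1}X}$ for $g\in G$. Thus $\varphi_X|_\A$ depends only on the orbit of $X$, and it determines the state $\int_G\varphi_{gX}\,dg$ of $\F$. Let $Y\in\gv$, and let $f_R(x)=f(x/R)/R$ with $\int f=1$. The operator $\gamma_X(Y(f_R))$ is the sum of the constant $(X,Y)$ and of currents smeared with functions $e^{i\nu x}f_R(x)$. Here $(\cdot,\cdot)$ is a fixed nonzero multiple of the scalar product, and the frequencies $\nu$ do not depend on $R$. In $\geo$ the smeared currents have mean $0$ and variance $O(1/R)$. So
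\[
\lim_{R\to\infty}\int_G\varphi_{gX}\big(e^{iY(f_R)}\big)dg=\int_Ge^{i(gX,Y)}dg .
\]
This is the Fourier transform of the invariant measure on the orbit, and it determines the orbit.

\emph{The Lie algebra of $G$.} Write $\gv=\gz\oplus\gk$, where $\gk$ consists of currents of $\C$. The map $X\mapsto iX_0$ embeds $\gk$ in ${\rm Lie}(G)$. The charge of a central element of $\gk$ acts trivially on $\gv$, so it vanishes. Hence $\gk$ is semisimple and its derivations are inner. Every element of ${\rm Lie}(G)$ therefore has the form $Q-iX_0$, where $X\in\gk$ and $Q$ acts trivially on $\gk$. Moreover every orbit in $\gv$ meets $\gz\oplus\mathfrak t$, with $\mathfrak t$ a Cartan subalgebra of $\gk$. This abelian space of currents generates a subnet whose central charge is its dimension. That dimension is thus at most $c$.

\emph{Surjectivity.} Let $\varphi$ be a primary KMS state of $\A$. Extend it to $\F$ by (K3), and write the generator of $g_t$ as $Q-iX_0$. Since $Q$ fixes $X$, it commutes with $\gamma_X$. By \eqref{twist} the extension has the form $\psi\circ\gamma_X$, where $\psi$ is a primary KMS state w.r.t.\ $\alpha_t=\tau_t\circ\Ad e^{tQ}$.

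We claim that $Q=0$. Otherwise, by faithfulness, $Q$ rotates a plane in $\gz$ with some frequency $\mu\ne0$. Identify this plane with $\mathbb C$, and let $W(f)$ be the Weyl operator of a test function $f$ with values in it. Then $\alpha_t(W(f))=W(f_t)$, and
\[
W(\pm f)^*\alpha_t(W(\pm f))=e^{i\theta(t)}W(\pm(f_t-f)).
\]
For a suitable orientation of the plane, $\theta'(0)$ is a positive multiple of $\int p(p-\mu)|\hat f(p)|^2dp$. Choose $f$ with $\theta'(0)<0$.

By the KMS condition, for a unitary $w$ the function $\psi(w^*\alpha_t(w))$ is the Fourier transform of a probability measure $\nu$ with $\int e^{-p}d\nu(p)=1$. Multiplying the two functions for $w=W(\pm f)$, we obtain such a measure with
\[
\hat\nu(t)=e^{2i\theta(t)}|\psi(W(f_t-f))|^2 .
\]
Its mean lies in $[0,\infty]$ by Jensen's inequality. Use Fatou's lemma for $p>0$ and dominated convergence for $p<0$. This gives
\[
\theta'(0)=\lim_{t\to0}\frac1{t^2}\int_0^t{\rm Im}\,\hat\nu
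=\lim_{t\to0}\int\frac{1-\cos tp}{t^2p}\,d\nu(p)\ge\frac12\int p\,d\nu(p)\ge0,
\]
a contradiction.

So $\psi$ is a primary KMS state of $\U^{\otimes n}\otimes\C$ w.r.t.\ translations. By the argument of \cite[Prop.~5.4]{CLTW1} it is a product of primary KMS states of the factors. By (K1) and (K2), $\psi=\varphi_{X'}$ with $X'\in\gz$. Hence $\varphi=\varphi_{X'+X}|_\A$.
\end{proof}

\subsection{Examples}\label{examples}

Strong additivity passes to fixed point nets of compact groups \cite{Xu05}. We check that the entropy condition passes as well when the symmetry is generated by currents. The estimate is a rigorous form of the one in \cite{CHMP}.

\begin{proposition}
Let $\F$ be a conformal net which satisfies \eqref{hyp}. Let $G$ be a compact Lie group of inner symmetries whose Lie algebra consists of charges of currents. Then $\F^G$ satisfies \eqref{hyp}.
\end{proposition}
\begin{proof}
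On $\F(I_2)\otimes\F(I_4)$, the conditional expectation property of relative entropy \cite{OP} gives
\[
m_\F(\ell)-m_{\F^G}(\ell)=S\Big(\omega\,\Big\|\int_G\omega\circ(\Ad g\otimes\id)\,dg\Big).
\]
Let $V(g)$ be the standard implementation of $\Ad g\otimes\id$ w.r.t.\ $\Omega$. By monotonicity, the right-hand side is at most the von Neumann entropy of the density matrix $D=\int_GV(g)|\Omega\>\<\Omega|V(g)^*dg$.

For $g=e^{itX_0}$ the same automorphism is implemented by $e^{itX(f_\ell)}$, with $f_\ell$ as in \eqref{plateau}. By \eqref{BD} with $\Gamma=1$,
\[
\|V(g)\Omega-\Omega\|^2\le2\|e^{itX(f_\ell)}\Omega-\Omega\|^2=O(t^2\ell).
\]
So the Laplacian $\Lambda\geq0$ of $G$ has expectation $O(\ell)$ in $D$. The cyclic representation generated by $\Omega$ embeds in $L^2(G)$. Hence the entropy of $D$ is at most
\[
\ell^{-1}{\rm Tr}(D\Lambda)+\log{\rm Tr}_{L^2(G)}e^{-\Lambda/\ell}=\tfrac12\dim G\,\log\ell+O(1).\qedhere
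\]
\end{proof}

Condition \eqref{hyp} is also stable under tensor products and finite index inclusions. It passes to tensor factors of a strongly additive net, because Proposition \ref{energy} gives $m(\ell)\le\frac c6\ell+O(1)$ for each factor. It holds for finite index subnets of free fermion nets \cite{LX18}. Consequently it holds for $\U$, for the $SU(N)_k$ nets, for their tensor products, and for the fixed points of these under any closed group of symmetries generated by charges. For the Virasoro net with $c=1$ one finds $\F=SU(2)_1$, $G=SO(3)$ and $\gv/G=[0,\infty)$, in agreement with \cite{CLTW2}.

\appendix
\section{Local compactness of states with bounded energy}

Here $\A$ is any conformal net.

\begin{proposition}\label{tight}
Let $I\Subset\RR$, and let $e_k\in\A(I)$ be projections which tend strongly to $0$. Then there are numbers $\eta_k\to0$ such that $e_k\le\eta_k(1+P)$, and such that $\pi(e_k)\le\eta_k(1+L_0)$ in every representation $\pi$.
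\end{proposition}
\begin{proof}
We use the formalism of \cite{HT1,HT2}. It assigns a vacuum Hilbert space to every disc $D$, and a vector $|a_1\cdots a_n\>_D$ to operators placed on disjoint arcs in $D$. Operators placed on the boundary act in the usual way. A univalent map of discs acts by moving the insertions. Theorem A of \cite{HT2} states that, for disjoint discs $D_1,D_2\subset D$ which may touch $\partial D$, the map
\[
|a\>_{D_1}\otimes|a'\>_{D_2}\longmapsto|a\,a'\>_D
\]
extends to a bounded operator.

Let $D$ be the closed upper half-plane with $\infty$ added. The map $z\mapsto z+i$ acts as $e^{-P}$. So for $a\in\A(I)$ and a local operator $a'$, the vector $e^{-P}ae^{-P}a'\Omega$ has $a$ inserted at height $1$ and $a'$ at height $2$. Take $D_2=D+2i$. Take for $D_1$ a smooth disc inside the strip $0<{\rm Im}\,z<2$ whose oriented boundary contains a neighbourhood of $\bar I+i$ in $\RR+i$. We obtain
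\[
\|e^{-P}ae^{-P}\|\le C\chi(a^*a)^{1/2},
\]
where $\chi$ is the normal state of $\A(I)$ given by the vacuum vector of $D_1$. Hence $\|e_ke^{-P}\|\to0$. Cutting the spectrum of $P$ at a slowly growing level gives $e_k\le\eta_k(1+P)$ with $\eta_k\to0$.

To pass to other representations we localize this inequality, as in \cite{FH}. Let $0\le f\le1$ be smooth, compactly supported and equal to $1$ on $I$. Put
\[
g_n=\big(1-\tfrac1n\big)f+\tfrac1n(1-t_nw).
\]
Here $0\le w\le\frac12$ is a fixed, sufficiently wide bump supported away from $f$, and $t_n\in[0,1]$ is chosen so that $\int(1/g_n-n)=0$. Then there is a diffeomorphism $\gamma_n$ with $\gamma_n'=1/g_n$ which is the identity on $I$ and affine near $\infty$. We have $g_n\to f$ smoothly on $S^1$, and $\int g_n'^2/g_n$ is bounded.

Conjugate the inequality by $U(\gamma_n)$, which commutes with $e_k$, and let $n\to\infty$. By \eqref{schw} we get $e_k\le\eta_k(C+T(f))$. Both sides are affiliated with one local algebra, so the inequality holds in every representation. Finally $T_\pi(f)\le C'(1+L_0)$, with $C'$ independent of $\pi$. Enlarging $\eta_k$ by a constant factor completes the proof.
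\end{proof}

\end{document}
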